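# The geometric Breuil–Mézard conjecture by descent on slopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For odd $p$, we prove the geometric Breuil–Mézard conjecture for two-dimensional mod $p$ representations of $G_{\mathbb Q_p}$ without the $p$-adic local Langlands correspondence, and without distinguishing between residual representations. An estimate on $(\varphi,\Gamma)$-modules shows that the trianguline variety is finite over a Fredholm hypersurface. A descent on slopes then reduces all weights to the potentially Barsotti–Tate case. The argument works over every finite extension of $\mathbb Q_p$.

## 1. Introduction

The purpose of this paper is to give a simpler proof of the main theorem of Emerton and Gee [EG14]. That theorem refines the conjecture of Breuil and Mézard [BM]: it computes the special fibre of a potentially semistable lifting ring, as a cycle, from the reduction of a representation of $\mathrm{GL}_2(\mathbb Z_p)$. By patching, it suffices to show that every component of such a ring carries an automorphic point.

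We show first that every component of the trianguline variety is automorphic. Suppose not, and let $\mu$ be the infimum of the slopes on the non-automorphic components. A maximum principle gives a point of weight two on such a component, with slope close to $\mu$. If its triangulation is saturated, the point is potentially Barsotti–Tate, and hence automorphic. Otherwise, saturating gives a point of slope less than $\mu$. That point is automorphic, and the original point is its companion. Either way we have a contradiction.

Section 2 recalls the local results we use. Section 3 proves the maximum principle and contains most of the work. Section 4 carries out the descent and deduces the identity of cycles. An appendix checks that sufficiently general semistable representations lie on the trianguline variety.

### 1.1. Statement of the result

Let $K/\mathbb Q_p$ have degree $d$. Let $E/\mathbb Q_p$ be a large finite extension, with integers $\mathcal O$, uniformiser $\varpi$ and residue field $\mathbb F$. Fix a continuous $\bar r:G_K\to\mathrm{GL}_2(\mathbb F)$, with universal lifting ring $R$.

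A *type* is a triple $t=(\lambda,\tau,*)$. Here $\lambda=(a_\iota,b_\iota)_{\iota:K\hookrightarrow E}$ consists of integers with $b_\iota\ge0$, $\tau$ is an inertial type, and $*\in\{\mathrm{st},\mathrm{cr}\}$. Let $R(t)$ be the reduced $\mathcal O$-flat quotient of $R$ for potentially semistable, respectively potentially crystalline, lifts with Hodge–Tate weights $(a_\iota,a_\iota+b_\iota+1)$ and inertial type $\tau$. By [Kis08], $R(t)/\varpi$ is zero or equidimensional of dimension $d+4$. Its cycle is
$$Z(R(t)/\varpi)=\sum_{\dim R/\mathfrak p=d+4}\operatorname{length}(R(t)/\varpi)_{\mathfrak p}\cdot\mathfrak p .$$

**1.1.1. Definition.** Let $\sigma^*(\tau)$ be the representation of $\mathrm{GL}_2(\mathcal O_K)$ attached to $\tau$ in Henniart's appendix to [BM]. It depends on $*$ only for scalar $\tau$, when $\sigma^{\rm st}(\tau)$ is a twist of Steinberg and $\sigma^{\rm cr}(\tau)$ is a character. Put
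$$\sigma(t)=\sigma^*(\tau)\otimes\bigotimes_\iota\bigl({\det}^{a_\iota}\otimes\operatorname{Sym}^{b_\iota}E^2\bigr).$$
Each Serre weight $\sigma$, that is, each irreducible smooth $\mathbb F$-representation of $\mathrm{GL}_2(\mathcal O_K)$, is the reduction of $\sigma(t_\sigma)$ for some $t_\sigma=(\lambda_\sigma,\mathbf 1,\mathrm{cr})$. Choose one, and set $\mathcal C_\sigma=Z(R(t_\sigma)/\varpi)$.

**1.1.2. Theorem.** *Suppose that $p>2$. Let $t$ be a type, and let $n_\sigma$ be the multiplicity of $\sigma$ in the semisimplified reduction of $\sigma(t)$. Then*
$$Z(R(t)/\varpi)=\sum_\sigma n_\sigma\,\mathcal C_\sigma .$$
*The same holds for lifting rings with fixed determinant.*

**1.1.3. Remark.** For $K=\mathbb Q_p$ this is the main theorem of [EG14], with the cycles defined as in §3 there, and without the hypothesis on $\bar r$. Our proof for $\mathbb Q_p$ uses base change, so we work with general $K$ throughout. This also gives the case $n=2$ of [EG14, Conj. 4.2.1], which to our knowledge was available for $K\neq\mathbb Q_p$ only in restricted weights.

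**1.1.4. Remark.** The earlier proofs all use the $p$-adic local Langlands correspondence and the description of its locally algebraic vectors. Emerton and Gee build on Kisin's multiplicity bound [Kis09a] and the weight part of Serre's conjecture. Paškūnas [Paš] uses his theory of blocks; further residual representations were treated by Hu–Tan [HT] and Sander [San]. Tung [Tun] covers all $\bar r$ by applying Colmez's functor to a patched module, with separate arguments for reducible components and for one block when $p=3$.

Here Sections 3 and 4.2 replace that theory. We need no functor between Galois and $\mathrm{GL}_2(\mathbb Q_p)$-representations, no classification of mod $p$ representations of $\mathrm{GL}_2(\mathbb Q_p)$, and no explicit deformation ring.

**1.1.5. Remark.** We do quote substantial general results: patching, automorphy lifting in the potentially Barsotti–Tate case, the basic geometry of the trianguline variety and patched eigenvariety, and the dimension of the stack of $(\varphi,\Gamma)$-modules. They are stated in Sections 2 and 4.1. All hold for arbitrary $K$, and none depends on the $p$-adic local Langlands correspondence.

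### 1.2. Acknowledgments

The passage from automorphy to cycles is due to Kisin [Kis09a], Gee–Kisin [GK] and Emerton–Gee [EG14]. Breuil, Hellmann and Schraen [BHS1] related the Breuil–Mézard conjecture to the automorphy of components of the trianguline variety; see also Bellovin [Bel]. Fredholm hypersurfaces come from Coleman–Mazur [CM]. Johansson–Newton [JN] find weight two points near the boundary of weight space, and Newton–Thorne [NT] propagate automorphy along components.

The rank one estimates in §3.2 are those of Cherbonnier–Colmez [CC], in the tradition of Tate and Sen. Emerton, Gee, Pan and Zhu [EGPZ] use the reduced stack to prove finiteness of global deformation rings. Section 4.3 uses the classicality argument of Kisin and Chenevier and the lifting method of Khare–Wintenberger. What we believe to be new is Proposition 3.2.1, its consequences in §3.3, and the descent in §4.2.

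### 1.3. Notation and conventions

The prime $p$ is odd, and $\operatorname{val}(p)=1$. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $1$. Class field theory sends a uniformiser $\varpi_K$ to a geometric Frobenius. We write $z^{\mathbf k}=\prod_\iota\iota^{k_\iota}$ for algebraic characters of $K^\times$, and $\mathbb U$ for the open unit disc. Points of rigid spaces are classical points, with values in a varying finite extension $L/E$. Theorem 1.1.2 can be checked after enlarging $E$, which we do freely.

## 2. Background on trianguline representations

### 2.1. $(\varphi,\Gamma)$-modules

Let $\Gamma=\mathrm{Gal}(K(\mu_{p^\infty})/K)$, and let $k'$ be the residue field of $K(\mu_{p^\infty})$. The ring $\mathbf A^\dagger$ consists of the Laurent series in $X$ over $W(k')$ that converge on some annulus $\rho\le|X|<1$. Thus $\mathbf A^\dagger/p=k'((X))$. Write $|\cdot|_\rho$ for the Gauss norm. If $f\in\mathbf A^\dagger$ and $j\le\operatorname{ord}_X\bar f$ is an integer, then
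$$|f|_\rho\le\rho^{j}\quad\text{for all $\rho$ near $1$, with equality if } j=\operatorname{ord}_X\bar f. \tag{2.1.1}$$
For $\rho$ near $1$, the group $\Gamma$ preserves $|\cdot|_\rho$, and $|\varphi f|_\rho=|f|_{\rho^p}$.

Let $\theta\in\mathbf A^\dagger$ be Fontaine's element $[\epsilon]$, so that $\varphi\theta=\theta^p$ and $g\theta=\theta^{\varepsilon(g)}$. An element of a $(\varphi,\Gamma)$-module is uniquely of the form $z=\sum_{i=0}^{p-1}\theta^i\varphi(z_i)$, and one sets $\psi z=z_0$.

A finite $\mathbb F_p[G_K]$-module $N$ has an étale $(\varphi,\Gamma)$-module $D(N)$ over $k'((X))$. By [CC], a $G_K$-stable $\mathcal O_L$-lattice $T$ has a free étale $(\varphi,\Gamma)$-module $D^\dagger(T)$ over $\mathbf A^\dagger\otimes\mathcal O_L$, with reduction $D(T/p)$. Its base change to the Robba ring $\mathcal R_L$ is $D_{\rm rig}(T[1/p])$.

We use the following facts from [KPX, Thm. 4.4.5, §6.2].

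* **(R1)** The cohomology of a $(\varphi,\Gamma)$-module over an affinoid is a perfect complex in degrees $[0,2]$, compatible with base change. In rank one over $L$, the Euler characteristic is $-d$ and $\dim H^2\le1$.
* **(R2)** The rank one modules over $\mathcal R_L$ are the $\mathcal R(\eta)$, for characters $\eta:K^\times\to L^\times$. There is a nonzero map $\mathcal R(\eta)\to\mathcal R(\eta')$ exactly when $\eta=\eta'z^{\mathbf k}$ with $\mathbf k\ge0$.

### 2.2. The trianguline variety

Let $\mathcal T$ and $\mathcal W$ be the spaces of characters of $K^\times$ and $\mathcal O_K^\times$. A representation $r$ is *trianguline of parameter* $\delta\in\mathcal T^2$ if there is an exact sequence
$$0\to\mathcal R(\delta_1)\to D_{\rm rig}(r)\to\mathcal R(\delta_2)\to0 .$$
Call $\delta$ *regular* if neither $\delta_1/\delta_2$ nor its inverse has the form $z^{-\mathbf k}$ or $\varepsilon z^{\mathbf k}$ with $\mathbf k\ge0$. Let $U_{\rm tri}\subset(\operatorname{Spf}R)^{\rm rig}\times\mathcal T^2$ be the set of $(r,\delta)$ with $r$ trianguline of regular parameter $\delta$. Let $X_{\rm tri}(\bar r)$ be its Zariski closure.

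* **(T1)** $X_{\rm tri}(\bar r)$ is equidimensional of dimension $3d+4$, and $U_{\rm tri}$ is Zariski open and dense in it [BHS1, Thm. 2.6].
* **(T2)** At every point $(r,\delta)$, we have $\det r=\delta_1\delta_2$ and $\operatorname{val}\delta_1(\varpi_K)\ge0$, the Sen weights of $r$ are the weights of $\delta$, and there is a nonzero map $\mathcal R(\delta_1)\to D_{\rm rig}(r)$. These properties hold on $U_{\rm tri}$ and extend by density, using (R1) for the last.
* **(T3)** Suppose that $\delta$ is locally algebraic, its two weights at each $\iota$ are distinct, and $\delta_1/\delta_2$ is not algebraic on $\mathcal O_K^\times$. Then $X_{\rm tri}(\bar r)$ is normal at any point $(r,\delta)$ [BHS3, Cor. 3.7.10].

### 2.3. The reduced stack

Let $\mathcal X$ be the stack of rank two étale $(\varphi,\Gamma)$-modules. For a discrete $\mathbb F$-algebra $A$, a projective rank two étale $(\varphi,\Gamma)$-module over $(k'\otimes_{\mathbb F_p}A)((X))$ defines a point of $\mathcal X(A)$.

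The reduced substack $\mathcal X_{\rm red}$ is algebraic of finite type over $\mathbb F$, of dimension $d$. The map $\operatorname{Spf}R\to\mathcal X$ is versal of relative dimension $4$ [EG23, Thm. 6.5.1, Prop. 3.6.3]. Hence $\mathcal X_{\rm red}$ pulls back to $\operatorname{Spf}R/J$ for an ideal $J\ni\varpi$ with
$$\dim R/J\le d+4. \tag{2.3.1}$$

## 3. Points of weight two on the trianguline variety

### 3.1. Bounded representations modulo $p$

Let $N$ be a finite $\mathbb F_p[G_K]$-module. For $z\in D(N)$ put
$$v(z)=\lim_{m\to\infty}p^{-m}\operatorname{ord}_X(\varphi^mz),$$
where the order is computed in any fixed basis. Then $v-\operatorname{ord}_X$ is bounded, and $v(Xz)=v(z)+1$. So $D^+(N)=\{v\ge0\}$ is a $k'[[X]]$-lattice. It consists of the elements with bounded $\varphi$-orbit. In particular $D^+$ is a left exact functor, and $D^+(N)$ contains every $\varphi$-stable lattice.

Put $\Gamma_h=\Gamma\cap(1+p^h\mathbb Z_p)$. We always take $h\geq 1$ so large that $\Gamma_h=1+p^h\mathbb Z_p$ and $\Gamma_h$ acts trivially on $k'[[X]]/X^2$.

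**3.1.1. Definition.** An *$h$-lattice* in $D(N)$ is a $(\varphi,\Gamma)$-stable lattice $\mathfrak M$ such that $\psi\mathfrak M\subset X^{-h}\mathfrak M$ and $\Gamma_h$ acts trivially on $\mathfrak M/X\mathfrak M$. We call $N$ *$h$-bounded* if an $h$-lattice exists.

Taking intersections, images and sums of lattices shows that subobjects, quotients and finite direct sums of $h$-bounded modules are $h$-bounded. Moreover, every $h$-lattice satisfies
$$X^{2h+1}D^+(N)\subset\mathfrak M\subset D^+(N). \tag{3.1.2}$$
Indeed, $\psi(X^{-ph}\mathfrak M)\subset X^{-2h}\mathfrak M$, so $X^{-2h}\mathfrak M$ is $\psi$-stable. If $z\in XD^+(N)$, then $\varphi^mz\in\mathfrak M$ for large $m$, and so $z=\psi^m\varphi^mz\in X^{-2h}\mathfrak M$.

Let $J_h$ be the intersection of the open ideals $I\ni\varpi$ of $R$ for which $(R/I)^2$ is $h$-bounded. By the stability properties above and compactness, every open ideal containing $J_h$ is such an ideal.

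**3.1.3. Lemma.** *We have $J\subset\sqrt{J_h}$.*

*Proof.* It is enough to show that every continuous map $R/J_h\to A=\mathbb F'[[u]]$, with $\mathbb F'$ finite, kills $J$. Let $N_n=(A/u^n)^2$ be the resulting representations, which are $h$-bounded. Put
$$\mathfrak N=\varprojlim_n D^+(N_n),\qquad M=\mathfrak N[1/X].$$

By left exactness, $\mathfrak N$ is $u$-torsion free and $\mathfrak N/u$ injects into $D^+(N_1)$. The image of each $D^+(N_n)$ there contains an $h$-lattice, and hence contains $X^{2h+1}D^+(N_1)$. By compactness, so does $\mathfrak N/u$. Therefore $\mathfrak N$ is finite free over $k'[[u,X]]$. It follows that $M$ is projective of rank two over $(k'\otimes A)((X))$, with $M/u^n=D(N_n)$.

By (3.1.2) we have $\psi D^+(N_n)\subset X^{-2h}D^+(N_n)$ for all $n$. So $\psi$ preserves $M$. Thus $\varphi^*M\to M$ is surjective, and $M$ is étale.

The group $\Gamma_h$ acts trivially on the graded pieces $X^i\mathfrak M/X^{i+1}\mathfrak M$ of any $h$-lattice. Since $g^{p^s}-1=(g-1)^{p^s}$ in characteristic $p$, (3.1.2) shows that $\Gamma_{h+s}$ acts trivially on $\mathfrak N/X^j$ once $p^s\ge j+2h+1$. So the action of $\Gamma$ on $M$ is continuous for the discrete topology on $A$.

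Hence $\operatorname{Spf}A\to\mathcal X$ extends to $\operatorname{Spec}A$. As $A$ is reduced, it factors through $\mathcal X_{\rm red}$. ∎

### 3.2. Trianguline representations are bounded

**3.2.1. Proposition.** *Let $U\subset\mathcal T^2$ be an affinoid. There is an $h$ such that $T/p$ is $h$-bounded for every finite $L/E$ and every stable $\mathcal O_L$-lattice $T$ in a trianguline representation with parameter in $U(L)$.*

*Proof.* We bound $\psi$ and $\gamma-1$ on circles, for a norm defined by $T$. The point is that a line over a valued field has only one norm up to scaling, so that estimates in rank one do not depend on $T$. Constants depend only on $K$ and $U$ unless they carry a subscript $T$.

*Step 1: a common annulus.* Write $U=\operatorname{Sp}B$. For a prime $\mathfrak q$ of $B$, (R1) and generic freeness give finitely many extensions of $\mathcal R(\delta_2)$ by $\mathcal R(\delta_1)$ over $B/\mathfrak q$ that span $\operatorname{Ext}^1$ at every point of a dense Zariski open subset. By Noetherian induction, finitely many families suffice for all points of $U$.

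So there is $\rho_0<1$ such that every extension
$$0\to\Lambda_1\to D\to\Lambda_2\to0,\qquad\Lambda_i=\mathcal R(\delta_i),\quad\delta\in U(L),$$
is defined on the annulus $\rho_0\le|X|<1$. We take $\rho_0$ near $1$ and outside $p^{\mathbb Q}$. Put $\rho_m=\rho_0^{1/p^m}$ and $\Lambda_3=\operatorname{Hom}(\Lambda_2,\Lambda_1)$.

Let $\mathcal H_m$ be the ring of Laurent series over $W(k')\otimes L$ that converge on $|X|=\rho_m$. A subscript $m$ on a module denotes its base change to $\mathcal H_m$. Since $\rho_m\notin p^{\mathbb Q}$, the ring $\mathcal H_m$ is a finite product of complete *fields*, permuted by $\varphi$. We estimate norms one factor at a time.

*Step 2: rank one.* Let $e=\operatorname{ord}_X(\bar\theta-1)$. We claim that there are $\gamma\in\Gamma$ of infinite order and constants $m_0,c$ such that, for $m\ge m_0$, the following hold on each $\Lambda_{i,m}$:

* (a) $\|\gamma-1\|\le\rho_m^{e+1}$;
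* (b) $\|\varphi\psi\|\le\rho_m^{-c}$;
* (c) $\|w\|\le\rho_m^{-c}\|(\gamma-1)w\|$ whenever $\psi w=0$.

Choose finitely many generators $g_j$ of the universal $\Lambda_i$ over $B$, on a closed annulus containing the circle $|X|=\rho_0$. Take $\gamma$ with $\varepsilon(\gamma)=1+p^n$. If $n$ is large, continuity gives $(\gamma-1)g_j=\sum_k a_{jk}g_k$ with $|a_{jk}|\le1/p$. We may also assume that $\gamma$ acts trivially on $k'[[X]]/X^{e+2}$.

At a point of $U$, let $b$ be a generator $g_j$ of largest norm in the line $\Lambda_{i,0}$. Then $\gamma b=\eta b$ with $|\eta-1|\le1/p$, and the same holds for the basis $\varphi^mb$ of $\Lambda_{i,m}$. By (2.1.1), $|\gamma X/X-1|_{\rho_m}\le\rho_m^{e+1}$ for large $m$. This gives (a).

The elements $X^j$, for $0\le j<p^n$, form an orthogonal basis of $\mathcal H_m$ over $\varphi^n\mathcal H_{m-n}$, because their norms lie in distinct cosets of the value group. The $\theta^j$ form another basis, and the change of basis is a fixed invertible matrix over $\varphi^n\mathbf A^\dagger$. Scale the norms on $\Lambda_i$ so that $\varphi$ is isometric. By (2.1.1) there is a constant $c'$ such that, for large $m$ and $w=\sum_j\theta^j\varphi^n(w_j)$,
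$$\rho_m^{c'}\max_j\|w_j\|\le\|w\|\le\max_j\|w_j\| .$$
The operator $\varphi\psi$ retains the terms with $p\mid j$, which gives (b). Next,
$$(\gamma-1)w=\sum_j\theta^j\varphi^n\bigl((\theta^j\gamma-1)w_j\bigr).$$
If $p\nmid j$, then $|\theta^j-1|_{\rho_{m-n}}=\rho_{m-n}^e$. So (a) gives $\|(\theta^j\gamma-1)w_j\|=\rho_m^{ep^n}\|w_j\|$, and (c) follows.

*Step 3: the norm defined by $T$.* Now let $D=D_{\rm rig}(T[1/p])$, and fix a basis of $D^\dagger(T)$. For $m$ large in terms of $T$, it is a basis of $D_m$, and defines a supremum norm $|\cdot|_m$. The matrices of $\varphi$ and $\gamma$ are invertible over $\mathbf A^\dagger\otimes\mathcal O_L$. By (2.1.1), they change these norms by factors between $\rho_m^{c_T}$ and $\rho_m^{-c_T}$. Since $\prod_m\rho_m>0$, the limit
$$\|z\|_m=\lim_{j\to\infty}|\varphi^jz|_{m+j}$$
defines a norm on $D_m$ for *every* $m\ge0$. Both $\varphi$ and $\gamma$ are isometries for these norms, and $\|z\|_m/|z|_m\to1$ uniformly in $z$ as $m\to\infty$.

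*Step 4: rank two.* Fix $m\ge m_0$ and write $\rho=\rho_m$. Give $\Lambda_{1,m}$, $\Lambda_{2,m}$ and $\Lambda_{3,m}$ the subspace, quotient and operator norms. Estimates (a)–(c) apply to them.

Let $z\in D_m$. By (a) for $\Lambda_2$, we can write $(\gamma-1)z=z_1+z_2$ with $z_1\in\Lambda_{1,m}$ and $\|z_2\|\le\rho\|z\|$. As $\gamma$ is an isometry, $\|z_1\|\le\|z\|$. So (a) for $\Lambda_1$ gives
$$\|(\gamma-1)^2z\|_m\le\rho_m\|z\|_m. \tag{3.2.2}$$

Write $P=\varphi\psi$, and choose a linear section $s:\Lambda_{2,m}\to D_m$ of norm at most $\rho^{-1}$. Then $s_0=P(s)$, computed in $\operatorname{Hom}(\Lambda_2,D)_m$, is again a section. The element $s-s_0\in\Lambda_{3,m}$ is killed by $\psi$, and
$$(\gamma-1)(s-s_0)=(1-P)(\gamma-1)s .$$
Here $(\gamma-1)s$ lies in $\Lambda_{3,m}$ and has norm at most $\rho^{-1}$. By (b) and (c), $\|s_0\|\le\rho^{-2c-1}$.

Since $s_0$ is in the image of $\varphi$, the decomposition $D_m=\Lambda_{1,m}\oplus s_0\Lambda_{2,m}$ is $P$-equivariant. Applying (b) to both summands, and using that $\varphi$ is an isometry, we get
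$$\|\psi z\|_{m-1}\le\rho_m^{-3c-1}\|z\|_m. \tag{3.2.3}$$

*Step 5: reduction modulo $p$.* Put $\rho=\rho_{m_0}$ and $D^+=D^+(T/p)$. Suppose that $z\in D^\dagger(T)$ is defined on $\rho\le|X|<1$, in the model of Step 1. A coefficient that is nonzero modulo $p$ has absolute value greater than $1/p$. Applying this to the coordinates of $\varphi^jz$ and letting $j\to\infty$ gives
$$\rho^{v(\bar z)}\le p\,\|z\|_{m_0}. \tag{3.2.4}$$

Let $\bar z\in\psi(D^+)$; this set contains $D^+$. For any $m>m_0$ we can write $\bar z=\psi^{m-m_0}\bar z_m$ with $\bar z_m\in D^+$. Lift $\bar z_m$ to $z_m\in D^\dagger(T)$ without increasing the pole orders of its coordinates. These orders are bounded independently of $m$, so $\|z_m\|_m\le2$ for $m$ large in terms of $T$. Then $z=\psi^{m-m_0}z_m$ lifts $\bar z$, and (3.2.3) gives
$$\|z\|_{m_0}\le C:=2\prod_{j>m_0}\rho_j^{-3c-1}<\infty .$$

The constant $C$ does not depend on $T$ or $L$. Choose $h$ with $\rho^{-h}\ge pC$. By (3.2.4), $\psi(D^+)\subset X^{-h}D^+$. By (3.2.2) and (3.2.4), $(\gamma-1)^{2h+2}D^+\subset XD^+$. So $\gamma^{p^s}$ acts trivially on $D^+/XD^+$ when $p^s\ge2h+2$. After increasing $h$, the lattice $D^+$ is an $h$-lattice. ∎

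### 3.3. Analysis of components

Let $\bar r_v:G_{K_v}\to\mathrm{GL}_2(\mathbb F)$ be finitely many representations as above, with lifting rings $R_v$. Put $d_v=[K_v:\mathbb Q_p]$, and for some $g\ge0$ set
$$Y=\mathbb U^g\times\prod_vX_{\rm tri}(\bar r_v),\qquad a=\prod_v\delta_{v,1}(\varpi_{K_v}).$$
The *slope* of $y\in Y$ is $s(y)=\operatorname{val}a(y)\ge0$.

By (2.3.1), we can choose $d_v+4$ elements $f_{v,i}$ of the maximal ideal of $R_v$ such that $R_v/(J,(f_{v,i})_i)$ is Artinian. Together with the coordinates on $\mathbb U^g$ and the restrictions of the $\delta_v$ to units, they define a map
$$f:Y\to\mathcal B:=\mathbb U^{\,g+\sum_v(d_v+4)}\times\prod_v\mathcal W_v^2 .$$
By (T1), $\dim Y=\dim\mathcal B$.

**3.3.1. Proposition.** *The map $(f,a):Y\to\mathcal B\times\mathbb G_m$ is finite.*

*Proof.* Let $V$ be an affinoid open in the target, with preimage $Y_V$. By (T2), each $|\delta_{v,1}(\varpi_{K_v})|$ is at most $1$, and $|\delta_{v,2}(\varpi_{K_v})|$ is its inverse. Since $|a|$ is bounded below on $Y_V$, each $\delta_v$ stays in an affinoid open $U_v\subset\mathcal T_v^2$.

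Take $h$ from Proposition 3.2.1 for $U_v$. Every element of $J_h\subset R_v$ then has absolute value at most $|\varpi|$ at the points of $U_{\rm tri}$ above $U_v$. By density, the same holds at all points of $X_{\rm tri}(\bar r_v)$ above $U_v$.

By Lemma 3.1.3, a power of the maximal ideal of $R_v$ lies in $(J_h,(f_{v,i})_i)$. So generators of the maximal ideal are bounded on $Y_V$ by a constant less than $1$.

Thus $Y_V$ is a closed analytic subspace of some $V\times\mathbb U^N\times\mathbb G_m^{N'}$, contained in the product of $V$ with a closed polydisc and closed annuli. It is therefore affinoid and proper over $V$, and hence finite by Kiehl's theorem. ∎

**3.3.2. Lemma.** *Let $H\subset\mathbb U^n\times\mathbb G_m$ be a closed analytic subset over $E$, of pure codimension one, on which the last coordinate satisfies $|a|\le1$. Let $(b_0,a_0)\in H$ and $\kappa>0$. Then there is $(b,a)\in H$ with $\operatorname{val}a<\operatorname{val}a_0+\kappa$, such that the $1+b_i$ are roots of unity of distinct $p$-power orders.*

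*Proof.* Put $u=1/a$. Then $H$ is closed in $\mathbb U^n\times\mathbb A^1$ and avoids $|u|<1$.

We first find an equation for $H$. Tate algebras over $\mathbb C_p$ are factorial. So on each closed polydisc $\{|b|\le r,\ |u|\le S\}$, the reduced ideal of $H$ has a generator $F_S$, which we normalise by $F_S(b,0)=1$. The ratio of two such generators is a unit equal to $1$ at $u=0$, and so is within $S_0/S$ of $1$ on $|u|\le S_0$. Hence the $F_S$ converge as $S\to\infty$, and their limit is the unique normalised generator.

By uniqueness these limits glue as $r\to1$ and descend to $E$. We obtain an equation
$$F=1+\sum_{k\ge1}c_k(b)u^k .$$
As $F$ has no zero with $|u|<1$, each $c_k$ lies in $\mathcal O[[b]]$. By the Newton polygon, the least value of $\operatorname{val}a$ on the fibre of $H$ over $b$ is $\min_k\operatorname{val}c_k(b)/k$.

Choose $k$ with $\operatorname{val}c_k(b_0)\le k\operatorname{val}a_0$. Write $c_k=\varpi^jc$ with $\bar c\ne0$, so that $\operatorname{val}\varpi^j\le k\operatorname{val}a_0$. Let $b^\alpha$ be the lexicographically least monomial of $\bar c$.

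Take the $1+b_i$ to be $p$-power roots of unity with $\operatorname{val}b_1$ small and the later $\operatorname{val}b_i$ successively much smaller. Then $b^\alpha$ gives the unique dominant term of $c(b)$, and we can ensure that $\operatorname{val}c(b)<\kappa$. The fibre over this $b$ contains the required point. ∎

Say that $y\in Y$ has *weight two* if, for every $v$, the characters $\delta_{v,1}\varepsilon^{-1}$ and $\delta_{v,2}$ are smooth and have distinct restrictions to $\mathcal O_{K_v}^\times$. Products of normal spaces in characteristic zero are normal. So by (T3), a point of weight two lies on a unique irreducible component of $Y$.

**3.3.3. Corollary.** *Let $Z$ be an irreducible component of $Y$, let $z\in Z$, and let $\kappa>0$. Then $Z$ contains a point of weight two and slope less than $s(z)+\kappa$.*

*Proof.* Each connected component of $\mathcal B$ is an open polydisc. As coordinates on $\mathcal W_v^2$ take $(\delta_{v,1}\varepsilon^{-1})(x)-1$ and $\delta_{v,2}(x)-1$, where $x$ runs through a $\mathbb Z_p$-basis of a complement to the torsion in $\mathcal O_{K_v}^\times$.

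By Proposition 3.3.1, the image of $Z$ in $\mathcal B\times\mathbb G_m$ is closed and irreducible, of codimension one. Apply Lemma 3.3.2 to it. ∎

## 4. Global patching arguments

### 4.1. The patched module

Let $F$ be an imaginary CM field. Assume that $F/F^+$ is unramified at all finite places and split above $p$, and that $[F^+:\mathbb Q]$ is even. We use the definite unitary group in two variables over $F^+$ that is quasi-split at all finite places.

Global representations of $G_F$ are polarised, with multiplier $\varepsilon^{-1}$. Equivalently, they extend to $\mathcal G_2$-valued representations of $G_{F^+}$ as in [BLGGT, §1.1]. Their lifts are required to be unramified outside $p$.

Call $(F,\bar\rho)$ *suitable* if $\bar\rho$ has an automorphic lift, $\bar\rho(G_{F(\zeta_p)})$ is adequate, and $\zeta_p\notin\overline F^{\ker\operatorname{ad}\bar\rho}$. For each $v\mid p$ of $F^+$, choose $\tilde v\mid v$, and put $K_v=F_{\tilde v}$ and $\bar r_v=\bar\rho|_{G_{K_v}}$. By [GK, App. A], there is a suitable pair in which each $K_v$ is $K$ and each $\bar r_v$ is an unramified twist of $\bar r$.

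Fix any suitable pair. Choose a split place $v_1\nmid p$ with $\mathbf Nv_1\not\equiv1\pmod p$, at which $\bar\rho(\mathrm{Frob})$ is scalar. Every local lift at $v_1$ is unramified, and the lifting ring is formally smooth. Take the tame level to be a small principal congruence subgroup at $v_1$ and hyperspecial elsewhere. Put $G_p=\prod_{v\mid p}\mathrm{GL}_2(K_v)$ and $K_p=\prod_{v\mid p}\mathrm{GL}_2(\mathcal O_{K_v})$.

Patching at all places above $p$ ([CEG+, §2], [BHS1, Thm. 3.5]) provides:

* a power series ring $S_\infty$ over $\mathcal O$, with augmentation ideal $\mathfrak a$;
* an $S_\infty$-algebra $R_\infty=(\widehat\bigotimes_{v\mid p}R_v)[[x_1,\dots,x_g]]$;
* a unitary Banach representation $\Pi$ of $G_p$ with a commuting action of $R_\infty$, such that $\Pi[\mathfrak a]$ is completed cohomology localised at $\bar\rho$.

To match §1.1, we twist the $G_p$-action of [BHS1] by $\varepsilon^{-1}\circ\det$. For a tuple of types $t=(t_v)$, let $R_\infty(t)$ be the corresponding quotient of $R_\infty$, and let $W_t$ be a stable lattice in $\bigotimes_v\sigma(t_v)$. Form $Y$ as in §3.3, and write its points as $(x,\delta)$, with $x$ a point of $R_\infty[1/p]$.

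We use the following properties. The first two are part of the patching construction; compare [CEG+, Lems. 4.17, 4.18].

* **(P1)** There is an exact functor $W\mapsto M(W)$ from finitely generated $\mathcal O$-modules with continuous $K_p$-action to finitely generated $R_\infty$-modules. If $W$ is $\mathcal O$-free, then $M(W)$ is finite free over $S_\infty$, and its fibre at $x$ is dual to $\operatorname{Hom}_{K_p}(W,\Pi[\mathfrak m_x])$. Each $\Pi[\mathfrak m_x]$ is admissible.
* **(P2)** The action on $M(W_t)$ factors through $R_\infty(t)$, which is zero or equidimensional of dimension $\dim S_\infty$. The global deformation ring of type $t$ is a quotient of $R_\infty(t)/\mathfrak a$.
* **(P3)** Let $\mathcal E$ be the set of $(x,\delta)$ such that Emerton's Jacquet module of $\Pi[\mathfrak m_x]^{\rm an}$ has an eigenvector of character $\delta_B\cdot\bigotimes_v(\delta_{v,1}\varepsilon^{-1}\otimes\delta_{v,2})$, where $\delta_B$ is the modulus character. Then $\mathcal E$ is a union of irreducible components of $Y$ [BHS1, Prop. 3.7, Thm. 3.21].
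* **(P4)** Suppose that $\delta$ has integral weights $h_{1,\iota}>h_{2,\iota}$ at every embedding $\iota$ of every $K_v$. For a set $S$ of embeddings, let $\delta^S$ be obtained by multiplying $\delta$ by $(\iota^{h_{2,\iota}-h_{1,\iota}},\iota^{h_{1,\iota}-h_{2,\iota}})$ for each $\iota\in S$. If $(x,\delta^S)\in\mathcal E$, then $(x,\delta)\in\mathcal E$ [BHS2, Thm. 1.4].

Call $t$ *automorphic* if, for every choice of a geometric irreducible component of each $R_v(t_v)[1/p]$, some automorphic lift of $\bar\rho$ lies on the chosen components.

* **(P5)** Potentially crystalline types with all Hodge–Tate weights $(0,1)$ are automorphic. Indeed, such representations are potentially diagonalisable by work of Kisin [Kis09b] and Gee (see [GK, Lem. 4.4.1]), so [BLGG, Thm. A.4.1] applies. Compare [GK, Cor. 4.4.3].

**4.1.1. Lemma.** *There is an integer $m>0$, independent of $t$, such that if $t$ is automorphic, then $M(W_t)$ is free of rank $m$ at every generic point of $\operatorname{Spec}R_\infty(t)$.*

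*Proof.* For large $E$, the components of $R_\infty(t)$ correspond to tuples of local components [BLGHT, Lem. 3.3]. So each contains a point $x$ coming from an automorphic lift. The local factors of the automorphic representation are generic, so $R_\infty(t)[1/p]$ is regular at $x$ [All, Thm. D].

By (P1) and (P2), $M(W_t)$ is maximal Cohen–Macaulay, and hence free at $x$. Each $\sigma^*(\tau_v)$ occurs once in the local factor at $v$. By multiplicity one [Rog, Ch. 11], the rank at $x$ is therefore the dimension of the invariants of the level at $v_1$ in an unramified principal series. This number is independent of $x$ and $t$. ∎

### 4.2. Descent on slopes

**4.2.1. Theorem.** *For every suitable pair, $\mathcal E=Y$.*

*Proof.* Suppose not. Let $\mu\ge0$ be the infimum of the slope on the components of $Y$ not contained in $\mathcal E$. Put $\kappa=\min_v\operatorname{val}\varpi_{K_v}$. By Corollary 3.3.3, one of these components contains a point $y=(x,\delta)$ of weight two with $s(y)<\mu+\kappa$. Only one component passes through $y$, so $y\notin\mathcal E$ by (P3).

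Let $r_v$ be the local representations at $x$. Saturate the image of a nonzero map $\mathcal R(\delta_{v,1})\to D_{\rm rig}(r_v)$. By (R2), $r_v$ is trianguline of parameter $(\delta_{v,1}z^{-\mathbf k},\delta_{v,2}z^{\mathbf k})$ for some $\mathbf k\ge0$. Comparing Sen weights shows that each $k_\iota$ is $0$ or $1$. So these parameters form $\delta^S$ for some set $S$. They are regular, since the smooth part of each ratio is ramified. Hence $(x,\delta^S)\in Y$.

Suppose that $S\neq\emptyset$. Then $s(x,\delta^S)\le s(y)-\kappa<\mu$, so $(x,\delta^S)\in\mathcal E$. By (P4), $y\in\mathcal E$, a contradiction.

Suppose that $S=\emptyset$. In each triangulation the weights of the submodule exceed those of the quotient, so $r_v$ is de Rham. Its inertial type $\tau_v$ is the sum of the two distinct characters given by $\delta_{v,1}\varepsilon^{-1}$ and $\delta_{v,2}$. Thus $r_v$ is potentially crystalline with weights $(0,1)$.

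By (P5), Lemma 4.1.1 and (P1), $\Pi[\mathfrak m_x]$ contains $\bigotimes_v\sigma^{\rm cr}(\tau_v)$. Its smooth vectors are admissible, so after extending scalars they contain an irreducible principal series of this inertial type. Taking its Jacquet module gives a point $(x,\delta')\in\mathcal E$ with $\delta'=\delta$ on units.

By (T2) there is a nonzero map $\mathcal R(\delta'_{v,1})\to D_{\rm rig}(r_v)$. By (R2) its composite to $\mathcal R(\delta_{v,2})$ vanishes. It therefore lands in $\mathcal R(\delta_{v,1})$, and (R2) forces $\delta'_{v,1}=\delta_{v,1}$. Comparing determinants gives $\delta'=\delta$. So again $y\in\mathcal E$, a contradiction. ∎

### 4.3. Arbitrary weights and types

**4.3.1. Proposition.** *Let $t_v=(\lambda_v,\mathbf 1,\mathrm{st})$ for all $v$. Then the global deformation ring of type $t$ is finite over $\mathcal O$, and all its $\overline{\mathbb Q}_p$-points are automorphic.*

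*Proof.* Let $V_\lambda$ be the algebraic factor of $\bigotimes_v\sigma(t_v)$, let $I\subset K_p$ be the Iwahori subgroup, and let $W$ be a stable lattice in $V_\lambda\otimes\operatorname{Ind}_I^{K_p}\mathbf 1$. It suffices to show that the support of $M(W)$ contains $\operatorname{Spec}R_\infty(t)$. Indeed, $R_\infty(t)$ is then finite over $S_\infty$ by (P1), and $M(W)/\mathfrak a$ is dual to a space of classical forms.

The support is closed, and $R_\infty(t)$ is flat over each $R_v(t_v)$. So by Lemma A.1, we need only consider points $x$ at which every $r_v$ is general in the sense of the appendix. Lemma A.2 gives a triangulation of each $r_v$ such that $(x,\delta)\in Y$, every $k_\iota:=h_{1,\iota}-h_{2,\iota}$ is positive, and no $\delta_{v,1}/\delta_{v,2}$ is algebraic.

By Theorem 4.2.1, the Jacquet module has an eigenvector $w$ corresponding to $\delta$. Regard $w$ as a vector of $\Pi[\mathfrak m_x]^{\rm an}$ fixed by the upper unipotent subgroup of $K_p$. It is a highest weight vector for the Lie algebra, with the highest weight of $V_\lambda$.

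Let $\mathsf f_\iota$ be the lowering operator at $\iota$. The vector $\mathsf f_\iota^{k_\iota}w$ is the image of a singular vector of the Verma module. If it were nonzero, it would be a Jacquet module eigenvector corresponding to $\delta^{\{\iota\}}$. Then (P3) and (T2) would give a nonzero map $\mathcal R(\delta_{v,1}\iota^{-k_\iota})\to D_{\rm rig}(r_v)$. But by (R2), this module has no nonzero map to either $\mathcal R(\delta_{v,1})$ or $\mathcal R(\delta_{v,2})$.

So all the $\mathsf f_\iota^{k_\iota}w$ vanish, and $w$ lies in a locally algebraic subrepresentation $V_\lambda\otimes\pi$. The Jacquet module of the smooth representation $\pi$ contains an unramified character, so $\pi^I\ne0$. By (P1), $x$ lies in the support of $M(W)$. ∎

**4.3.2. Corollary.** *For every suitable pair, every tuple of types $t$ is automorphic.*

*Proof.* Choose a component of each $R_v(t_v)$, and let $R^{\rm gl}$ be the global deformation ring with these local conditions. Then $\dim R^{\rm gl}\ge1$ [BLGGT, Prop. 1.5.1].

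Choose a solvable totally real extension of $F^+$, linearly disjoint from $\overline F^{\ker\bar\rho}(\zeta_p)$, over which every $\tau_v$ becomes trivial. Let $F'$ be its compositum with $F$. The pair $(F',\bar\rho|_{G_{F'}})$ is suitable.

Restriction makes $R^{\rm gl}$ finite over the semistable deformation ring for $F'$ [BLGGT, Lem. 1.2.3]. By Proposition 4.3.1, it is therefore finite over $\mathcal O$. Since it has positive dimension, it has a $\overline{\mathbb Q}_p$-point $\rho$. The same proposition shows that $\rho|_{G_{F'}}$ is automorphic. So $\rho$ is automorphic by solvable descent [BLGHT, Lem. 1.4]. ∎

### 4.4. The proof of Theorem 1.1.2

The theorem is invariant under unramified twists. So we may choose a suitable pair and a place $v_0$ with $\bar r_{v_0}=\bar r$. At each other place above $p$, fix a type with $R_v(t_v)\ne0$; an automorphic lift supplies one. Let $W'$ be the tensor product of the lattices for these types, and put
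$$B=\Bigl(\widehat\bigotimes_{v\ne v_0}R_v(t_v)\Bigr)[[x_1,\dots,x_g]].$$

Fix a prime $\mathfrak p\ni\varpi$ of $R$ of dimension $d+4$. Let $\mathfrak P\subset R_\infty$ be a generic point of $\operatorname{Spec}\bigl((R/\mathfrak p)\widehat\otimes B\bigr)$, and let $c>0$ be the length of this ring at $\mathfrak P$. For a finite smooth $\mathbb F$-representation $W$ of $\mathrm{GL}_2(\mathcal O_K)$, set
$$\ell(W)=\operatorname{length}M(W\otimes W')_{\mathfrak P}.$$
By (P1), $\ell$ is additive in exact sequences.

Let $t$ be any type at $v_0$. The module $M(W_t\otimes W')$ is $\varpi$-torsion free. By Corollary 4.3.2 and Lemma 4.1.1, it has rank $m$ at every generic point of $R(t)\widehat\otimes B$. The localisation of this ring at $\mathfrak P$ is zero or one-dimensional. The associativity formula for multiplicities [Mat, Thm. 14.7], followed by flatness of $R\to R\widehat\otimes B$, gives
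$$\ell(W_t/\varpi)=m\cdot\operatorname{length}\bigl((R(t)/\varpi)\widehat\otimes B\bigr)_{\mathfrak P}=mc\cdot\operatorname{length}(R(t)/\varpi)_{\mathfrak p}.$$

Apply this to $t$ and to each $t_\sigma$. Since $\ell(W_t/\varpi)=\sum_\sigma n_\sigma\ell(\sigma)$, the two cycles in the theorem have the same coefficient at $\mathfrak p$.

Finally, fix a determinant $\xi$ compatible with $t$. As $p$ is odd, every lift of $\bar r$ is uniquely the twist of a lift of determinant $\xi$ by a residually trivial character. This identifies $R(t)$ with $R^\xi(t)[[x]]$, where $x$ records an unramified twist. Modulo $\varpi$, the twisting isomorphism depends only on $\det\bar r$. Pullback of cycles along the adjunction of $x$ is injective, so the identity with fixed determinant follows. ∎

## Appendix A. Semistable points of the trianguline variety

Let $t=(\lambda,\mathbf 1,\mathrm{st})$, with weights $h_{1,\iota}>h_{2,\iota}$. Call a point $r$ of $R(t)[1/p]$ *general* if the linearised Frobenius on $D_{\rm st}(r)$ has distinct eigenvalues and preserves none of the Hodge lines.

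**A.1. Lemma.** *Being general is a dense Zariski open condition on $\operatorname{Spec}R(t)[1/p]$.*

*Proof.* The filtered $(\varphi,N)$-modules form a family over this ring [Kis08, Thms. 2.5.5, 2.7.6], so the condition is open.

Take a closed point lying on only one component. Its filtered module has a deformation over $L[[u]]$ that satisfies the condition over $L((u))$. Indeed, if $N=0$ we first perturb $\varphi$ to separate the eigenvalues, while if $N\ne0$ they are already distinct. We then perturb the Hodge lines.

Modulo each $u^n$, this deformation is a successive extension of admissible modules, and hence admissible. It therefore comes from a map $R(t)\to L[[u]]$. So the open set meets the given component. ∎

The next lemma is close to a result of Fruttidoro [Fru]. We include the short proof of the case we need.

**A.2. Lemma.** *A general $r$ is trianguline of a parameter $\delta$ with weights $(h_{1,\iota},h_{2,\iota})$, such that $\delta_1/\delta_2$ is not algebraic and $(r,\delta)\in X_{\rm tri}(\bar r)$.*

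*Proof.* After enlarging $L$, choose a $(\varphi,N)$-stable line in $D_{\rm st}(r)$. It is transverse to every Hodge line. By Berger's dictionary it defines a triangulation with $\delta_i=z^{\mathbf h_i}\mathrm{unr}(\alpha_i)$, where $\alpha_1\ne\alpha_2$ are the Frobenius eigenvalues. The last assertion still needs proof, since $\delta$ need not be regular.

Put $\eta_0=\delta_1/\delta_2$, so that $H^0(\mathcal R(\eta_0))=0$. Choose a small affinoid neighbourhood $V=\operatorname{Sp}A$ of $\eta_0$ in $\mathcal T_L$, such that $(\eta\delta_2,\delta_2)$ is regular for all $\eta\ne\eta_0$ in $V$. By (R1), after shrinking $V$, the cohomology of $\mathcal R_A(\eta)$ is computed by a complex $A^{d+j}\to A^j$ in degrees $1,2$, with $j\le1$.

The kernel of this map defines a subspace $Q\subset V\times\mathbb A^{d+j}$. Locally, $Q$ carries a family of extensions of $\mathcal R(\delta_2)$ by $\mathcal R(\eta\delta_2)$, specialising to $D_{\rm rig}(r)$ at a point $q$. Every component of $Q$ has dimension at least $2d+1$, while the fibre over $\eta_0$ has dimension at most $d+1$. So that fibre is nowhere dense.

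By [KL, Thm. 0.2], a family that is étale at a point comes from a family of Galois representations near that point. Shrink this neighbourhood of $q$ and choose a basis, so that the family consists of lifts of $\bar r$ and equals $r$ at $q$. Its points with $\eta\ne\eta_0$ map to $U_{\rm tri}$. They are dense, so $q$ maps to $X_{\rm tri}(\bar r)$. ∎
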